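# Voss's theorem for smooth Weingarten spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Voss proved in 1959 that a real-analytic Weingarten sphere in $\mathbb R^3$ is a surface of revolution. We remove the analyticity of the surface. A $C^\infty$ immersed sphere whose principal curvatures satisfy any nontrivial real-analytic relation is a surface of revolution, and is automatically analytic. The relation may be singular, and it may be elliptic, hyperbolic, degenerate or of mixed type. The statement fails for $C^k$ surfaces for every finite $k$. Rotational symmetry also holds for regular $C^\infty$ relations under a non-oscillation condition.

## 1. Introduction

Throughout, $\Sigma$ is a closed connected oriented surface and $X:\Sigma\to\mathbb R^3$ is a $C^\infty$ immersion. Its metric is $g$, its shape operator is $A$, its principal curvatures are $\kappa_+\ge\kappa_-$, and its mean and Gaussian curvatures are $H,K$. It is a *Weingarten surface* if $\kappa_+$ and $\kappa_-$ satisfy a relation.

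### Known results

For analytic surfaces, Hopf [H] determined the possible slopes of the relation at an umbilic. Voss [V] proved that every analytic Weingarten sphere is rotational.

For smooth spheres, the classical theory concerns relations that are elliptic at the umbilics, and concludes that the sphere is round. It is due to Hopf [H], Hartman–Wintner [HW], Chern [Ch] and Gálvez–Mira [GM]. Gálvez–Mira–Tassi [GMT] need only that the curvatures approach the diagonal inside a wedge of strictly negative slopes.

Yau's Problem 58 [Y] asks about the non-elliptic smooth case. Cheng [C] recently proved Hopf's slope theorem for smooth surfaces. He also showed that closed $C^4$ surfaces satisfying the particular relation $\kappa_2=c\kappa_1^3$ are ellipsoids of revolution. Fernández–Mira [FM] had given $C^2$ counterexamples to the latter statement. Guilfoyle–Klingenberg [GK] record as open the question whether smooth Weingarten spheres are rotational. Some condition on the relation is necessary (Section 8).

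### New results

An **analytic relation** is an identity $W(\kappa_+,\kappa_-)=0$, where $W$ is real-analytic near the attained values and does not vanish identically on any open set. Its zero set may have arbitrary singularities. Every nontrivial polynomial relation between $H$ and $K$ is an example.

**Theorem A.** *A $C^\infty$ immersed sphere in $\mathbb R^3$ that satisfies an analytic relation is a real-analytic surface of revolution.*

A **regular relation** is an identity $\Phi(H,K)=0$ or $W(\kappa_+,\kappa_-)=0$, where $\Phi$ or $W$ is $C^\infty$ with nonzero differential at the attained values. Off the diagonal it defines a smooth curve in the plane of principal curvatures.

We call a regular relation **non-oscillating** if the following holds at each attained point off the diagonal. If the curve is locally a graph $k_\pm=F(k_\mp)$ and $F'$ vanishes to infinite order at the point, then $F'$ is monotone on a small interval on each side of it. The condition is empty unless the curve has contact of infinite order with a horizontal or vertical line.

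**Theorem B.** *A $C^\infty$ immersed sphere in $\mathbb R^3$ that satisfies a non-oscillating regular relation is a surface of revolution.*

Both theorems come from a description of the umbilics in every genus. At an umbilic with $A=cI$, write the surface as a graph $u$ over its tangent plane. Let $u_c$ be the graph of the tangent sphere or plane of curvature $c$. The umbilic has *finite order* if $u-u_c$ has a first nonzero homogeneous Taylor term $P$, necessarily of degree $n\ge3$. The *principal cross* at a non-umbilic point is the unordered pair of principal directions.

**Theorem C.** *Suppose that $\Sigma$ is not a round sphere and satisfies an analytic or a regular relation.*

1. *Every umbilic has finite order.*
2. *The principal cross extends continuously to the complement of a finite set of isolated umbilics. Each of these is either a **pole**, where $P=a(x^2+y^2)^k$ and the index is $1$, or a **saddle**, where $P$ is harmonic and the index is $1-n/2$.*
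3. *Near each pole the surface is rotational.*
4. *If the relation is analytic or non-oscillating and there is a pole, then $\Sigma$ is a sphere of revolution.*

Say that a relation *meets the diagonal with slope $\sigma$* if $(k_+-c)/(k_--c)\to\sigma$ along a sequence of its points tending to some $(c,c)$.

**Corollary D.** *(i) A smooth sphere satisfying an analytic or regular relation is round, unless the relation meets the diagonal with one of the slopes $3,5,7,\dots$ or their reciprocals. In particular it is round if $W$ is regular and $W_{k_+}W_{k_-}\ge0$ on the diagonal.*

*(ii) If $\Sigma$ has genus $\mathsf g\ge1$ and satisfies an analytic or non-oscillating regular relation, its principal cross has at most $4\mathsf g-4$ singular points. If $\mathsf g\ge2$, the relation meets the diagonal with slope $-1$.*

Section 8 shows that Theorem A fails for $C^k$ ovaloids with polynomial relations, and that Theorem B fails for $C^1$ relations. We do not decide whether non-oscillation can be dropped from Theorem B. It is used only in Case 2 of Proposition 9. Our results concern $C^\infty$ surfaces, so they do not contain Cheng's $C^4$ theorem.

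### Method

Finding a pole by counting indices goes back to Hopf and Voss. Without analyticity there are three obstacles.

* Umbilics might have infinite order. For a finite nonzero slope this is excluded in [GMT] and [C]. At slopes $0$ and $\infty$ the equation degenerates, and we use a global argument with geodesics of an auxiliary conformal metric (Section 3). It is modelled on the theory of developable surfaces [HN].
* Umbilics need not be isolated. An iterated blow-up shows that the non-isolated ones carry no index (Section 4).
* Symmetry must be continued through changes of type and singular points of the relation (Sections 5 and 6).

Angular energy estimates and completion along meridian geodesics were used for the cubic relation in [C].

## 2. The local form of the relation

A smooth function is *flat* at a point if its Taylor series there is zero. We write $\operatorname{ord}$ for the order of vanishing, possibly infinite. A non-flat smooth function of one variable is locally a power of the variable times a nonvanishing smooth function. Put $\Delta=H^2-K\ge0$.

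We use four known results.

* **Joris's theorem** ([J]; see also [KMW]). If $f$ is a real function on a manifold and $f^m,f^{m+1}$ are $C^\infty$ for some $m\ge1$, then $f$ is $C^\infty$.
* **Bers–Nirenberg** [BN]. Let $F$ be a Lipschitz complex function on a disc with $|F_{\bar z}|\le\vartheta|F_z|+C|F|$ a.e., where $\vartheta<1$. Then locally $F=e^s\,(f\circ\chi)$, with $s$ continuous, $f$ holomorphic and $\chi$ a bi-Hölder homeomorphism. In particular, if $F$ vanishes to infinite order at a point, it vanishes near that point.
* **Hartman–Nirenberg** [HN]. If $P\in C^2(\mathbb R^2)$ and $\det D^2P\equiv0$, the graph of $P$ is a cylinder. Thus $D^2P$ is a scalar function times $\ell\otimes\ell$ for a fixed linear form $\ell$.
* **Hopf's polynomial lemma** ([H]; in this form [C, Lemma 2.2]). Let $P\neq0$ be a real homogeneous polynomial in $x,y$ of degree at least $3$. If $(1+\sigma)^2\det D^2P=\sigma(\operatorname{tr}D^2P)^2$ with $\sigma\in\mathbb R\setminus\{0,-1\}$, then $P=a(x^2+y^2)^k$.

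Until Section 8, $\Sigma$ satisfies the hypotheses of Theorem C. Near each attained value $\omega$ of $(H,K)$, the attained values satisfy an equation of one of three forms:

* **(A)** $\Phi(H,K)=0$, with $\Phi$ a nonzero square-free analytic germ;
* **(R)** $\Phi(H,K)=0$, with $\Phi$ smooth and $d\Phi(\omega)\ne0$;
* **(S)** $\omega=(c,c^2)$ and $H=G(\sqrt\Delta)$, with $G$ smooth and $G'(0)=0$.

Only a relation $W=0$ at a diagonal point needs comment. Put $w(H,y)=W(H+y,H-y)$. If $W$ is analytic, then $w(H,y)w(H,-y)$ is a nonzero analytic function of $(H,y^2)$, and its square-free part gives (A). If $W$ is regular and $w_y(c,0)\ne0$, then $\sqrt\Delta=Y(H)$ with $Y$ smooth, and $\Phi=H^2-K-Y(H)^2$ gives (R). If $W$ is regular and $w_y(c,0)=0$, we get (S).

The next lemma lifts the curvatures smoothly to the branches of a singular relation.

**Lemma 1.** *In cases (A) and (R) there are a neighbourhood $V$ of $\omega$, finitely many smooth curves $\nu_i(t)$ with $\nu_i(0)=\omega$ and $\nu_i-\omega$ not flat at $0$, and $C^\infty$ functions $t_i$ on $\Omega=(H,K)^{-1}(V)$, such that:*

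* *the sets $\{t_i\neq0\}$ are disjoint and their union is $\Omega\cap\{(H,K)\ne\omega\}$;*
* *$(H,K)=\nu_i(t_i)$ on $\{t_i\ne0\}$;*
* *$|t_i|^m\le C|(H,K)-\omega|$ for some $m$ and $C$.*

*Proof.* In case (R), use a coordinate along the curve $\Phi=0$.

In case (A), let $\nu_j:(\mathbb C,0)\to(\mathbb C^2,\omega)$ be the normalizations of the branches of the complex curve $\Phi=0$. A branch that is not invariant under conjugation has no real point near $\omega$ other than $\omega$. An invariant branch can be parametrized so that its real points correspond exactly to real $t$. For such a branch, let $t_i(q)$ be the parameter of $(H,K)(q)$ if this point lies on the branch, and $0$ otherwise.

The local ring of a reduced curve contains the conductor ideal of its normalization [GLS, Chapter I.3]. So for every large $m$ there is a holomorphic germ $G_{i,m}$ with $G_{i,m}\circ\nu_j=\delta_{ij}t^m$. Fix such an $m$. For small $V$, both $t_i^m=G_{i,m}(H,K)$ and $t_i^{m+1}=G_{i,m+1}(H,K)$ are smooth on $\Omega$. By Joris's theorem $t_i$ is smooth. The first identity also gives the bound. ∎

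Now let $\omega=(c,c^2)$, and put
$$B=A-cI,\qquad h=H-c .$$
The tensor $B$ satisfies the Codazzi equation and has eigenvalues $h\pm\sqrt\Delta$.

Along a branch, $h$ and $\Delta$ are smooth functions of $t$, not both flat. If $\operatorname{ord}\Delta<2\operatorname{ord}h$, put $\mu=\infty$. Otherwise $h$ has finite order and $\Delta/h^2$ is smooth in $t$; let $\mu$ be its value at $0$. In case (S), put $\mu=\infty$. We obtain:

$$\text{As } B\to0 \text{ with } B\ne0,\ \text{ the ratio }\Delta/h^2\text{ has only finitely many limit values }\mu\in[0,\infty].\tag{1}$$

## 3. There are no umbilics of infinite order

In graph coordinates at an umbilic $p$, let $b$ be the matrix of the bilinear form $g(B\cdot,\cdot)$. Then
$$b=\frac{D^2u}{\sqrt{1+|Du|^2}}-c(I+Du\otimes Du)=\frac{D^2(u-u_c)}{\sqrt{1+|Du|^2}}+O(|D(u-u_c)|).$$
Hence $p$ has infinite order exactly when $B$ is flat at $p$. Otherwise the leading term of $b$ is $D^2P$.

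**Proposition 2.** *For every $c$, the tensor $B=A-cI$ is nowhere flat.*

*Proof.* The set where $B$ is flat is closed and is not all of $\Sigma$. Suppose it is nonempty, and take a boundary point $p$. Then $p$ lies in the closure of $\{B\ne0\}$.

In cases (A) and (R), choose $t=\pm t_i$ so that $p$ lies in the closure of $U=\{t>0\}$. In case (S), let $U=\{B\ne0\}$. Near $p$, the tensor $B$ vanishes on $\partial U$. So $1_UB$ is Lipschitz there, and its derivative vanishes a.e. outside $U$. Let $\mu\in[0,\infty]$ be the number attached to $U$.

**Case $\mu>1$.** Near $p$ on $U$ we have $\Delta>0$ and $|dH|\le\vartheta|d\sqrt\Delta|$ for some $\vartheta<1$. Indeed $h'(t)/(\sqrt\Delta)'(t)\to\pm\mu^{-1/2}$, and in case (S) we have $G'(0)=0$.

In a conformal coordinate with $g=\lambda|dz|^2$, the Hopf differential $Q\,dz^2$ satisfies $|Q|=\lambda\sqrt\Delta$ and $Q_{\bar z}=\lambda H_z$. Thus on $U$
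$$|Q_{\bar z}|\le\vartheta\big||Q|_z\big|+C|Q|\le\tfrac\vartheta2\big(|Q_z|+|Q_{\bar z}|\big)+C|Q|.$$
So $1_UQ$ satisfies the Bers–Nirenberg inequality with constant $\vartheta/(2-\vartheta)<1$. It vanishes to infinite order at $p$, hence near $p$. This is a contradiction.

**Case $\mu<1$.** Near $p$ on $U$, the function $h$ has a fixed sign and $\sqrt\Delta\le\vartheta|h|$ with $\vartheta<1$. The Lipschitz tensor
$$T=\operatorname{sgn}(h)\,1_U\big((\operatorname{tr}B)I-B\big)$$
is divergence free by Codazzi. It satisfies $T\ge\epsilon(\operatorname{tr}T)I\ge0$ with $\epsilon=(1-\vartheta)/2$.

Let $\rho$ be the distance from $p$, and put $\mathcal I(R)=\int_{\rho<R}\operatorname{tr}T$. For small $R$, the divergence theorem for $T\nabla(\rho^2/2)$ gives
$$\epsilon R\,\mathcal I'(R)\le\int_{\rho<R}\langle T,\nabla^2(\rho^2/2)\rangle\le2\,\mathcal I(R).$$
So $R^{-2/\epsilon}\mathcal I(R)$ is nonincreasing. By flatness it tends to $0$ as $R\to0$. Hence $\mathcal I\equiv0$, a contradiction.

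**Case $\mu=1$.** Now use the whole branch, $U=\{t\ne0\}\subset\Omega$.

*Step 1: a conformal metric.* Put $m=\operatorname{ord}h$, and define smooth functions of $t$ by
$$\delta=2h\sqrt{\Delta/h^2},\qquad \kappa_1=c+h-\delta/2,\qquad\kappa_2=c+h+\delta/2 .$$
Then $\kappa_1,\kappa_2$ are the principal curvatures on $U$. Also $\operatorname{ord}\delta=m$ and $\operatorname{ord}(\kappa_1-c)\ge m+1$. Therefore
$$\varphi(t)=-\int_0^t\frac{\kappa_1'}{\delta}$$
is smooth. By Lemma 1, $\varphi$ is a smooth function on all of $\Omega$. So $\tilde g=e^{2\varphi}g$ is a smooth metric on $\Omega$, including at the umbilics. Let $\tilde K$ be its curvature.

The function $v=e^{-2\varphi(t)}|\delta(t)|$ is locally Lipschitz on $\Omega$. After shrinking $V$, it is comparable to $|t|^m$ on $\Omega$ and to $|B|$ on $U$.

On $U$ take curvature-line coordinates $g=\alpha^2dx^2+\beta^2dy^2$, with $\partial_x$ belonging to $\kappa_1$. The Codazzi equations are
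$$(\log\alpha)_y=\frac{(\kappa_1)_y}{\delta}=-\varphi_y,\qquad(\log\beta)_x=-\frac{(\kappa_2)_x}\delta=(\varphi-\log|\delta|)_x .$$
After reparametrizing $x$ and $y$ separately, we get
$$\tilde g=dx^2+J^2dy^2,\qquad J=1/v .$$
Thus the $\kappa_1$-curvature line $\gamma_q$ through any $q\in U$ is a $\tilde g$-geodesic. In $\tilde g$-arclength,
$$J''+\tilde KJ=0\quad\text{along }\gamma_q.\tag2$$

*Step 2: these lines stay near the umbilics.* Since $\Sigma$ is compact, $U_0=\{0<v<v_0\}$ has compact closure in $\Omega$ for small $v_0$. On this closure $\tilde K$ is bounded.

Suppose $q\in U_0$ and $\gamma_q$ first leaves $U_0$ at time $x_1$. By (2), $J$ is bounded up to that time, so the exit occurs where $v=v_0$. There $|J|+|J'|\le C$, because $v$ is Lipschitz. Solving (2) back to $q$ gives $1/v(q)\le Ce^{C|x_1|}$. So the exit times in both directions tend to infinity as $v(q)\to0$.

The ratio $\zeta=J'/J$ solves $\zeta'=-\zeta^2-\tilde K$. A solution that exists on $[x-1,x+1]$ satisfies $|\zeta(x)|\le C_0$, where $C_0$ depends only on $\sup|\tilde K|$. Therefore, for every $L$,
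$$\gamma_q([-L,L])\subset U_0\quad\text{and}\quad|J'/J|\le C_0\text{ on }[-L,L],\qquad\text{if }v(q)>0\text{ is small enough}.\tag3$$

Choose $q_j\in U$ with $q_j\to p$. A subsequence of the $\gamma_{q_j}$ converges to a complete $\tilde g$-geodesic $\gamma:\mathbb R\to\overline{U_0}$ with $\gamma(0)=p$. By (3), $B=0$ along $\gamma$. Along a further subsequence, the functions $J\circ\gamma_{q_j}/J(q_j)$ converge to a *positive* solution of (2) along the whole of $\gamma$.

*Step 3: $\varphi$ is flat at every point $\gamma(x_0)$.* Let $q\in U$ be at small distance $d$ from $\gamma(x_0)$. The line $\gamma_q$ cannot cross $\gamma$ transversally. Otherwise it would cross some $\gamma_{q_j}$ transversally, although both are tangent to the same line field on $U$.

Let $y$ be the signed $\tilde g$-distance from a short arc of $\gamma$ around $\gamma(x_0)$. Along a nearby unit-speed geodesic, $|y''|\le C|y|$. So $y$ has a simple zero nearby unless $|y'(0)|\le C|y(0)|$. It follows that, with a suitable orientation, $\gamma_q'(0)$ is within $O(d)$ of $\gamma'(x_0)$.

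By smooth dependence on initial data, $\gamma_q(-x_0)$ is within $O(d)$ of $p$. Now (3) and the flatness of $B$ at $p$ give
$$v(q)\le e^{C_0|x_0|}\,v(\gamma_q(-x_0))=O(d^N)\qquad\text{for every }N.$$
Outside $U$ we have $v=0$. Since $|\varphi|\le C|t|\le Cv^{1/m}$, the function $\varphi$ is flat at $\gamma(x_0)$.

*Step 4: conclusion.* By Step 3, $\gamma$ is a geodesic of $g$, and $\tilde K=K=c^2$ along it. The equation $J''+c^2J=0$ has a positive solution on $\mathbb R$ only if $c=0$. Then $A=0$ along the geodesic $\gamma$, so $X\circ\gamma$ is a complete straight line. This contradicts compactness. ∎

This proves Theorem C(1). It also shows that non-umbilic points are dense, since a connected open set of umbilics has $A=cI$ with $c$ constant.

## 4. Umbilics of finite order

Fix an umbilic $p$ and use the matrix $b$ of Section 3. A *blow-up* is a nonzero polynomial matrix
$$M(z)=\lim_j\lambda_j^{-1}\,b(p_j+\rho_jz)\quad\text{in }C^\infty_{\rm loc}(\mathbb R^2),\qquad p_j\to p,\quad\rho_j\to0,\quad\lambda_j>0 .$$
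For example, $D^2P$ is a blow-up.

The Codazzi equation gives $\partial_kb_{ij}-\partial_jb_{ik}=O(|b|)$, so every blow-up is a Hessian. By (1), the ratio $1-4\det M/(\operatorname{tr}M)^2$ takes finitely many values where $M\neq0$. Since $M$ is polynomial, a single $\mu\in[0,\infty]$ satisfies
$$4\det M\equiv(1-\mu)(\operatorname{tr}M)^2,\tag4$$
where $\mu=\infty$ means $\operatorname{tr}M\equiv0$. Applying this to $D^2P$ leaves three possibilities.

* If $\mu=\infty$, then $P$ is harmonic and $p$ is a saddle.
* If $\mu\ne1,\infty$, Hopf's lemma with $\sigma=(1-\sqrt\mu)/(1+\sqrt\mu)$ shows that $p$ is a pole.
* If $\mu=1$, then $P=a\ell^n$ for a linear form $\ell$. We call $p$ *cylindrical*.

In the first two cases $P_{zz}$ is a nonzero multiple of $z^{n-2}$ or of $\bar z^2|z|^{n-4}$, respectively. So $p$ is an isolated umbilic, of index $1-n/2$ or $1$. In case (S), only saddles occur.

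**Lemma 3.** *At a cylindrical umbilic $p$, the principal cross has a limit along non-umbilic points.*

*Proof.* Let $p_j\to p$ be non-umbilic. It suffices to show that a subsequence of $b(p_j)/|b(p_j)|$ converges to a nonzero multiple of $\ell\otimes\ell$.

We use the following zoom. Suppose $M_j\to M$ smoothly near $0$, that $M_j(0)\ne0$, and that $M$ vanishes at $0$ to exact order $k\ge1$. Write $M_j^{(i)}$ for the homogeneous Taylor terms, and set
$$\epsilon_j=\max_{i<k}\|M_j^{(i)}\|^{1/(k-i)} .$$
Then $0<\epsilon_j\to0$. By Taylor's theorem, a subsequence of $\epsilon_j^{-k}M_j(\epsilon_jz)$ converges in $C^\infty_{\rm loc}$ to a polynomial $\hat M$ of degree $k$. Its top-degree part is $M^{(k)}$. By the choice of $\epsilon_j$, it vanishes at $0$ to order less than $k$.

Start with $M_j=b(p_j+\cdot)$ and $k=n-2$. The result $\hat M$ is a blow-up whose top-degree part is a scalar polynomial times $\ell\otimes\ell$. Comparing top-degree parts in (4) gives $\mu=1$, so $\det\hat M\equiv0$. By Hartman–Nirenberg, $\hat M$ is a scalar polynomial times $\hat\ell\otimes\hat\ell$. Its top-degree part shows that $\hat\ell$ is proportional to $\ell$.

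If $\hat M(0)=0$, zoom again on the rescaled sequence. The same reasoning applies, and the order at $0$ drops each time. After at most $n-2$ steps the limit is nonzero at $0$. Its value there is a multiple of $\ell\otimes\ell$ and is a limit of positive multiples of $b(p_j)$. ∎

*Proof of Theorem C(2).* The principal cross is defined on a dense set and has a limit at every point other than the poles and saddles. These limits define a continuous extension.

Poles and saddles are isolated umbilics of nonzero index. They cannot accumulate at a cylindrical umbilic, because the cross has small oscillation near such a point. By compactness there are finitely many. ∎

A field of orthogonal crosses is a section of the unit circle bundle of the complex line bundle $(T\Sigma)^{\otimes4}$. The Poincaré–Hopf theorem therefore gives
$$\#\{\text{poles}\}-\sum_{\text{saddles}}\Big(\frac n2-1\Big)=\chi(\Sigma).\tag5$$

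**Lemma 4.** *At a pole, let $\bar u$ be the average of $u$ over rotations of the tangent plane. Then $u-\bar u$ is flat at the origin.*

*Proof.* Let $P=ar^{2k}$ in polar coordinates. Suppose $u-\bar u$ has a leading term $Q=r^Nq(\theta)\ne0$. Then $N>2k$ and $q$ has mean zero.

In the basis $r^{-1}\partial_\theta,\partial_r$, the shape operator of $\bar u$ is diagonal, with entries
$$\bar\kappa_1=c+2ka\,r^{2k-2}+\cdots,\qquad\bar\kappa_2=c+2k(2k-1)a\,r^{2k-2}+\cdots .$$
The shape operator of $u$ differs from it by $D^2Q+O(r^{N-1})$. The matrix $r^{2-2k}B$ is smooth in $(r,\theta)$ up to $r=0$ and has distinct eigenvalues there. So the principal curvatures of $u$ are smooth in $(r,\theta)$, and first-order perturbation gives
$$\begin{aligned}\kappa_1&=\bar\kappa_1+r^{N-2}(Nq+q'')+O(r^{N-1}),\\ \kappa_2&=\bar\kappa_2+r^{N-2}N(N-1)q+O(r^{N-1}).\end{aligned}$$

The attained curvatures form a set with empty interior, so $d\kappa_1\wedge d\kappa_2=0$. The leading term of this identity is
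$$(2k-1)\,q'''=N(N-2k)\,q' .$$
Since $N>2k$ and $q$ is periodic, $q'=0$. Hence $q=0$, a contradiction. ∎

## 5. A uniqueness lemma of mixed type

Write $j^2w$ for the list of derivatives of $w(s,\theta)$ of order at most $2$.

**Lemma 5.** *Let $w\in C^\infty([0,s_0]\times S^1)$ be flat along $s=0$. Suppose that for $s>0$*
$$s^2w_{ss}+a(s)w_{\theta\theta}+b(s)\,sw_s+d(s)w=f,\qquad\sup_\theta|f|\le Cs^{-M}\sup_\theta|j^2w|^2.\tag6$$
*Assume that $a,b,d$ are smooth on $[0,s_0]$, that $a$ does not change sign, and that $e^{\Lambda s}|a(s)|$ is nondecreasing for some $\Lambda\ge0$. Then $w=0$ for small $s$.*

*Proof.* Let $\|\cdot\|_k$ be the norm of $H^k(S^1)$, and let $\|\cdot\|=\|\cdot\|_0$.

*The quadratic error.* The quantity $Y=\|w\|_3+\|w_s\|_3$ controls every entry of $j^2w$ except $w_{ss}$. By (6),
$$\sup|w_{ss}|\le Cs^{-2}Y+Cs^{-M-2}\big(Y^2+\sup|w_{ss}|^2\big).$$
By flatness the quadratic terms can be absorbed for small $s$. So $\sup|w_{ss}|\le Cs^{-2}Y$, and $\|f\|\le Cs^{-M-4}Y^2$.

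Now apply $\|v\|_3^2\le\|v\|_{-1}\|v\|_7$ to $w$ and $w_s$. Their $H^7$ norms are $O(s^N)$ for every $N$. Hence, for small $s$,
$$\|f\|\le s\big(\|w\|_{-1}+\|sw_s\|_{-1}\big).\tag7$$

Put $s=e^{-x}$, and let primes denote $x$-derivatives. Then
$$w''+aw_{\theta\theta}+(1-b)w'+dw=f,$$
and $w$ and its derivatives decay faster than every exponential as $x\to\infty$.

*The case $a\le0$.* Let $w_n$ be the Fourier coefficients of $w$, and put $m_n=1+n^2|a|$. Then $m_n'\le Cm_n$ and $1\le m_n\le C(1+n^2)$. Define
$$\mathcal E=\sum_n\Big(|w_n|^2+\frac{|w_n'|^2}{m_n}\Big).$$
By (7), $\|f\|^2\le C\mathcal E$. Since $w_n''+m_nw_n=f_n+(b-1)w_n'+(1-d)w_n$, we get
$$\mathcal E'=\sum_n\Big(\frac{2\operatorname{Re}\big(\overline{w_n'}\,(w_n''+m_nw_n)\big)}{m_n}-\frac{m_n'|w_n'|^2}{m_n^2}\Big)\ge-C\mathcal E .$$
So $e^{Cx}\mathcal E$ is nonnegative and nondecreasing, and it tends to $0$. Hence it vanishes.

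*The case $a\ge0$.* We use a functional of the type introduced by Kato [K]. Multiplying $w$ by $e^{(1-b(0))x/2}$, we may assume
$$\|w''+aw_{\theta\theta}+d_0w\|\le Ce^{-x}\big(\|w\|+\|w'\|\big)$$
for a constant $d_0$. For $\tau\ge1$, put $v=e^{\tau(x-\log x)}w$ and $p=1-1/x$. Then
$$v''+(\tau^2p^2+d_0)v+av_{\theta\theta}=2\tau pv'+\tau x^{-2}v+f_1,\qquad\|f_1\|\le Ce^{-x}\big(\|v'\|+\tau\|v\|\big).$$

Let $\eta=\exp(\Lambda e^{-x})$, so that $(\eta a)'\le0$ and $\eta'/\eta=O(e^{-x})$. Define
$$\mathcal G=\eta\Big(\|v'\|^2+(\tau^2p^2+d_0)\|v\|^2-a\|v_\theta\|^2\Big).$$
Differentiate, use the equation, and discard the nonnegative term $-(\eta a)'\|v_\theta\|^2$. This gives
$$\frac{\mathcal G'}\eta\ge4\tau p\|v'\|^2+\frac{2\tau^2p}{x^2}\|v\|^2-\frac{2\tau}{x^2}\|v\|\|v'\|-Ce^{-x}\big(\|v'\|^2+\tau^2\|v\|^2\big).$$
Since $2\tau\|v\|\|v'\|\le\|v'\|^2+\tau^2\|v\|^2$, the right side is nonnegative for $x\ge x_0$, with $x_0$ independent of $\tau$.

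As $\mathcal G\to0$ at infinity, $\mathcal G\le0$ for $x\ge x_0$. Thus $(\tau^2p^2+d_0)\|w\|^2\le a\|w_\theta\|^2$ there. Letting $\tau\to\infty$ gives $w=0$. ∎

## 6. Continuation of rotational symmetry

Parametrize a rotational surface $S$ by
$$(r(s)\cos\theta,\ r(s)\sin\theta,\ z(s)),\qquad r'=\cos\psi,\quad z'=\sin\psi.\tag8$$
Its parallel and meridian curvatures are $\kappa_1=\sin\psi/r$ and $\kappa_2=\psi'$. With $\delta=\kappa_2-\kappa_1$,
$$\kappa_1'=\delta\,r'/r,\qquad(r\delta)'=r\kappa_2',\qquad r''=-\kappa_1\kappa_2r.\tag9$$

**Proposition 6.** *Let $S$ be a smooth rotational surface, parametrized by $s\in[0,s_0]$, where $s=0$ is a parallel circle or a point of the axis. Suppose that a piece of $\Sigma$ is the normal graph over $S$ of a function $\phi(s,\theta)$ that is flat along $s=0$. If the derivatives $\kappa_1',\kappa_2'$ of the curvatures of $S$ are not flat at $0$, then $\phi$ is independent of $\theta$ for small $s$.*

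*Proof.* Let $\omega$ be the value of $(H,K)$ at $s=0$. The points at $s=0$ are not saddles, so (A) or (R) holds at $\omega$. Put
$$\mathcal W(k_1,k_2)=\Phi\big(\tfrac{k_1+k_2}2,\,k_1k_2\big),\qquad\mathcal W_i(s)=\partial_i\mathcal W(\kappa_1(s),\kappa_2(s)).$$
The function $\mathcal W(\kappa_1(s),\kappa_2(s))$ is flat at $0$, because $\phi$ is. So is its derivative $\mathcal W_1\kappa_1'+\mathcal W_2\kappa_2'$. By (9), neither $\delta$ nor $r'$ is flat.

*Neither $\mathcal W_1$ nor $\mathcal W_2$ is flat.* If one were flat, both would be. Since $\mathcal W_1-\mathcal W_2=\delta\,\Phi_K$, the functions $\Phi,\Phi_H,\Phi_K$ would then all be flat along $S$. This is impossible in case (R). In case (A), $\Phi$ is square-free, so the ideal $(\Phi,\Phi_H,\Phi_K)$ contains a power of the maximal ideal. Then $(H,K)-\omega$ would be flat along $S$, and so would $\kappa_1'$, a contradiction.

Consequently, up to a flat function,
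$$-\frac{\mathcal W_1}{\mathcal W_2}=\sigma:=\frac{\kappa_2'}{\kappa_1'}=1+\frac{r\delta'}{r'\delta}.\tag{10}$$

*Linearization.* Let $\mathcal F[\phi]$ be $\Phi(H,K)$ evaluated on the normal graph of $\phi$. It is a smooth function of $s$ and $s^{-2}j^2\phi$, where the factor $s^{-2}$ allows for polar coordinates at the axis. It is invariant under translations and reflections of $\theta$.

A normal variation $w$ changes the shape operator by $\nabla^2w+wA^2$. So the linearization of $\mathcal F$ at $0$ is
$$Lw=\mathcal W_2\big(w_{ss}+\kappa_2^2w\big)+\mathcal W_1\Big(\frac{w_{\theta\theta}}{r^2}+\frac{r'}rw_s+\kappa_1^2w\Big).\tag{11}$$

Let $\bar\phi(s)$ be the angular mean of $\phi$, and let $w=\phi-\bar\phi$. The linearization $\bar L$ at $\bar\phi$ has coefficients depending only on $s$, and they differ from those of $L$ by flat functions. By reflection invariance, $\bar L$ has no $w_\theta$ or $w_{s\theta}$ term. Taylor's formula gives
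$$0=\mathcal F[\phi]=\mathcal F[\bar\phi]+\bar Lw+R,\qquad|R|\le Cs^{-4}|j^2w|^2 .$$
Subtracting the angular mean yields $\bar Lw=\bar R-R$.

Divide by the coefficient of $w_{ss}$, which has finite order, and multiply by $s^2$. We obtain (6), where up to flat functions
$$a=-\frac{s^2\sigma}{r^2},\qquad b=-\frac{s\sigma r'}r,\qquad d=s^2(\kappa_2^2-\sigma\kappa_1^2).\tag{12}$$

*The coefficients are smooth at $0$.* By (10), $s\sigma r'/r=sr'/r+s\delta'/\delta$ is smooth. At the axis, $r/s$ is smooth and positive, so $\sigma$ is smooth by (10).

At a parallel circle we need $s^2\sigma$ to be smooth. This follows from (10) if $l=\operatorname{ord}r'\le1$. If $l\ge2$, then $\kappa_1(0)=\pm1/r(0)\ne0$. By (9) we get in turn $\operatorname{ord}\kappa_2=l-1$, $\delta(0)\ne0$ and $\operatorname{ord}\kappa_1'=l$. So $\operatorname{ord}\kappa_2'=l-2$, and again $s^2\sigma$ is smooth.

Finally, $a$ is not flat, so it equals $s^j$ times a nonvanishing smooth function, with $j\ge0$. For small $s_0$, Lemma 5 applies and gives $w=0$. ∎

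**Corollary 7** (Theorem C(3)). *Near a pole, $\Sigma$ is rotational about the normal line.*

*Proof.* By Lemma 4, $\Sigma$ is the normal graph of a flat function over the graph $S$ of $\bar u$. The derivatives of both curvatures of $S$ have order $2k-3$. Apply Proposition 6. ∎

Fix a pole $p$, and let $E(s,\theta)=\exp_p(se^{i\theta})$ for $s\ge0$. Call $s_*>0$ *admissible* if $X\circ E$ has the form (8) on $[0,s_*]$, with $r>0$ on $(0,s_*]$. By Corollary 7, small values are admissible.

**Lemma 8.** *If $s_*$ is admissible, then $\delta$, $r'$ and $\kappa_1'$ are nowhere flat on $(0,s_*]$.*

*Proof.* If $\delta$ were flat at a point, then $\kappa_1'$ would be flat there by (9). The corresponding parallel would consist of umbilics of infinite order, contrary to Proposition 2. By (9), it remains to treat $r'$.

Suppose $r'$ is flat somewhere. Since $r'(0)=1$, there is a first such point $s_1$. There $\kappa_1(s_1)\ne0$, and by (9) both $\xi=\kappa_1-\kappa_1(s_1)$ and $\kappa_2$ are flat. In particular $\delta(s_1)\ne0$. From $(r\xi'/\delta)'=-\kappa_1\kappa_2r$ we get, just to the left of $s_1$,
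$$\xi''+\alpha\xi'=\beta\kappa_2,$$
with $\alpha,\beta$ smooth and $\beta(s_1)\ne0$.

Apply Lemma 1 at this non-umbilic value, using $(\xi,\kappa_2)$ as coordinates in place of $(H,K)$. Write the $i$-th branch as $(\xi_i(t),\eta_i(t))$. Along a meridian, put $x(s)=\xi_i(t_i(s))$ and $y(s)=\eta_i(t_i(s))$. These functions are smooth, and flat at $s_1$. They satisfy
$$x''+\alpha x'=\beta y$$
on $\{t_i\ne0\}$ and on the interior of $\{t_i=0\}$, hence everywhere by continuity.

If $\operatorname{ord}\eta_i\ge\operatorname{ord}\xi_i$, then $|y|\le C|x|$. Gronwall's inequality gives $x=0$ just to the left of $s_1$.

Otherwise $|x|\le C|y|^{1+\epsilon}$ for some $\epsilon>0$. Extend $x$ by zero to $s>s_1$, and let $m(s)=\sup_{[s,\infty)}|x|$. The Landau–Kolmogorov inequality on a half-line gives $|x'|+|x''|\le C_N\,m(s)^{1-2/N}$ on $[s,\infty)$, for every $N>2$. Hence
$$m(s)\le C_N\,m(s)^{(1+\epsilon)(1-2/N)} .$$
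For large $N$ the exponent exceeds $1$. Since $m(s)\to0$ as $s\to s_1$, again $x=0$ just to the left of $s_1$.

This holds for every branch. So $\xi$, and with it $r'$, vanishes on an interval to the left of $s_1$. This contradicts the choice of $s_1$. ∎

**Proposition 9.** *Suppose the relation is analytic or non-oscillating. If $s_*$ is admissible, so are slightly larger values.*

*Proof.* Since $r(s_*)>0$, the map $X\circ E$ embeds a thin annulus around $s=s_*$. Extend the profile smoothly past $s_*$ to obtain a rotational surface $S$. For any such extension, the annulus is the normal graph over $S$ of a function $\phi$ that vanishes for $s\le s_*$.

It suffices to show that $\phi$ is independent of $\theta$ near $s_*$. The annulus is then rotational, and the geodesics $E(\cdot,\theta)$ continue as its meridians. Shift $s$ so that $s_*=0$. By Lemma 8, $\kappa_1'$ is not flat at $0$.

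*Case 1: $\kappa_2'$ is not flat at $0$.* Apply Proposition 6.

*Case 2: $\kappa_2'$ is flat at $0$.* Then $(r\delta)'$ is flat while $\delta$ is not, so $\delta(0)\ne0$. The principal curvatures therefore extend to distinct smooth functions $\hat\kappa_1,\hat\kappa_2$ on the annulus. They satisfy an analytic or regular equation $\mathcal W(\hat\kappa_1,\hat\kappa_2)=0$. We claim that near the circle
$$\hat\kappa_2=F(\hat\kappa_1),\tag{13}$$
where $F$ is smooth, $F'(\kappa_1(0))=0$, and $F'$ is monotone on each side of $\kappa_1(0)$.

Suppose the relation is regular. The identity $\mathcal W_1\kappa_1'+\mathcal W_2\kappa_2'=0$ for $s\le0$ shows that $\mathcal W_1$ is flat in $s$. So $\mathcal W_2(0)\ne0$, and the relation has the form (13). Since $F'(\kappa_1(s))$ is flat and $\kappa_1'$ is not, $F'$ is flat at $\kappa_1(0)$. Non-oscillation gives the monotonicity.

Suppose the relation is analytic. Write $\mathcal W=(k_2-\kappa_2(0))^e\,\mathcal W^*$ with $\mathcal W^*(\cdot,\kappa_2(0))\not\equiv0$. The smooth function $\mathcal W^*(\hat\kappa_1,\hat\kappa_2)$ has finite order in $s$ along the circle, so it is nonzero on a dense set nearby. Hence $e\ge1$, and (13) holds with $F$ constant. This proves the claim.

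Now choose the extension $S$ by solving the regular system
$$r'=\cos\psi,\qquad z'=\sin\psi,\qquad\psi'=F(\sin\psi/r).$$
Both $S$ and the graph of $\phi$ satisfy (13), which is a smooth equation in the 2-jet near this non-umbilic circle. Linearizing as in (11), we find that $w=\phi$ satisfies (6) with the coefficients (12) exactly, where now $\sigma(s)=F'(\kappa_1(s))$.

Since $\kappa_1'$ is not flat, $\kappa_1$ is monotone for small $s\ge0$. So $\sigma$ is monotone there, with $\sigma(0)=0$. Hence $a=-s^2\sigma/r^2$ does not change sign, and $|a|$ is nondecreasing for small $s$. Lemma 5 gives $\phi=0$. ∎

## 7. Proofs of the main theorems

*Proof of Theorem C(4).* Let $s_\infty$ be the supremum of the admissible values.

If $s_\infty=\infty$, then $\exp_p$ is a local diffeomorphism on all of $T_p\Sigma$. It is therefore a covering map, with infinitely many sheets because $\Sigma$ is compact. So $p=E(s,\theta)$ for some $s>0$, and $p$ lies on a parallel of umbilics. This is impossible, because a pole is an isolated umbilic.

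Thus $s_\infty<\infty$, and $r(s_\infty)=0$ by Proposition 9. Since $|E_\theta|=r$, the curve $E(s_\infty,\cdot)$ is a single point $p'$. The linear equation $r''=-Kr$ gives $r'(s_\infty)\ne0$. At $s_\infty$ the vectors $(r'\cos\theta,r'\sin\theta,z')$ all lie in the tangent plane at $p'$. So $z'(s_\infty)=0$, and these vectors run once around the unit tangent circle.

Collapse the two boundary circles of $[0,s_\infty]\times S^1$ to points. Then $E$ induces a local homeomorphism $S^2\to\Sigma$, since near either end it gives geodesic polar coordinates. This is a covering of an orientable surface, hence a homeomorphism. So $\Sigma$ is a sphere of revolution. ∎

*Proof of Theorem B and Corollary D.* By (5), a non-round sphere has at least two poles. Theorem C(4) gives Theorem B.

At a pole, $(\kappa_+-c)/(\kappa_--c)$ tends to $(2k-1)^{\pm1}$ with $k\ge2$. This proves D(i).

In D(ii) there are no poles, by Theorem C(4). Each saddle has slope $-1$ and index at most $-1/2$. Now apply (5). ∎

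*Proof of Theorem A.* We may assume that $\Sigma$ is not round. By (5) and Theorem C(4) it is rotational, so only analyticity remains. We use the following fact. If a smooth function of one variable is given by a convergent Puiseux series on each side of a point, then both series equal its Taylor series, and the function is analytic there.

Let $r(s_0)>0$. By Lemma 8, the functions $\delta,r',\kappa_1'$ have no zeros on a small open interval on either side of $s_0$. There $\xi=|\kappa_1-\kappa_1(s_0)|$ is a parameter. Since $(\kappa_1,\kappa_2)$ lies on an analytic curve, Puiseux's theorem shows that $\kappa_2$ is a convergent Puiseux series in $\xi$. By (8) and (9),
$$d\log r=\frac{d\kappa_1}{\kappa_2-\kappa_1},\qquad ds=\pm\frac{dr}{\sqrt{1-r^2\kappa_1^2}} .$$
Both $\log r$ and $s$ have finite limits as $\xi\to0$. So termwise integration produces no logarithms or negative powers, and $r$ and then $|s-s_0|$ are convergent Puiseux series in $\xi$. Inverting, we see that $\kappa_2$ is a convergent Puiseux series in $|s-s_0|$ on each side. Hence the curvature $\kappa_2(s)$ of the profile is analytic, and so is the profile.

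Both points on the axis are poles, since their leading polynomials are rotation invariant. At a pole, $\delta/(\kappa_1-c)\to2k-2$. The first equation above then gives $r=\xi^{1/(2k-2)}$ times a convergent Puiseux series with nonzero constant term. So $\kappa_1$ is a convergent Puiseux series in $r$. Being smooth and even in $r$, it is analytic in $r^2$. The graph function satisfies $u'(r)=r\kappa_1/\sqrt{1-r^2\kappa_1^2}$, so it is analytic in $r^2$ as well. ∎

## 8. Sharpness

Genus zero is necessary: a thin tube around any closed space curve has one constant principal curvature. The regularity assumptions are tested by the familiar device of gluing rotational pieces to a sphere; compare [FM] and [GMT].

**Proposition 10.** *(i) For every finite $k\ge2$ there is a non-rotational $C^k$ ovaloid satisfying a nontrivial polynomial relation.*

*(ii) There is a non-rotational $C^\infty$ ovaloid whose pairs $(\kappa_+,\kappa_-)$ form an embedded regular $C^1$ arc, analytic except at one endpoint.*

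*Proof.* Fix a small $\rho_0>0$. Let $\chi(\rho)$ vanish for $\rho\ge\rho_0$. For $\rho<\rho_0$, let it equal $(\rho_0-\rho)^k$ in (i) and $e^{-1/(\rho_0-\rho)}$ in (ii). With $\rho=r^2$, define a rotational graph by
$$u'(r)=\frac{r\kappa_1}{\sqrt{1-r^2\kappa_1^2}},\qquad\kappa_1=1+\epsilon\chi(\rho).$$
Its meridian curvature is $\kappa_2=\kappa_1+2\epsilon\rho\chi'(\rho)\le\kappa_1$. For $\rho\ge\rho_0$ the graph lies on a unit sphere. For $\rho<\rho_0$ its only umbilic is the centre.

Replace three disjoint caps of the unit sphere by copies of this graph. For small $\epsilon>0$ the result is an ovaloid, of class $C^k$ in (i) and $C^\infty$ in (ii). It has three isolated umbilics, so it is not rotational.

Its curvature pairs form the arc $\rho\mapsto(\kappa_1,\kappa_2)$, $0\le\rho\le\rho_0$. In (i) this arc is polynomially parametrized, so it lies on an algebraic curve. In (ii) it is injective, and it is regular and analytic for $\rho<\rho_0$. At the endpoint,
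$$\frac{d\kappa_1}{d\kappa_2}=\frac{\chi'}{3\chi'+2\rho\chi''}\longrightarrow0,$$
so the arc is $C^1$. ∎
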